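# Prime divisors of orbits of rational maps: density zero without large Galois groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational function over a number field that is not post-critically finite, and suppose that $f^n(z)-\alpha$ has a bounded number of irreducible factors. We prove that, after a finite extension of the ground field, the primes dividing a nonzero term of any sequence $f^n(a)-\alpha$ have density zero. No extension is needed if $f$ has a suitable simple critical point. The results hold in every degree and use neither the $abc$ conjecture nor Vojta's conjecture. An example showing that the first theorem is sharp also disproves a conjecture of Fariña-Asategui and Radi.

## 1. Introduction

Let $K$ be a number field, let $f\in K(z)$ have degree $d\ge2$, and let $a,\alpha\in\mathbb P^1(K)$. Put
$$P_K(f,a,\alpha)=\{\mathfrak p:\ f^n(a)\equiv\alpha \ (\mathrm{mod}\ \mathfrak p)\text{ for some }n\ge0\text{ with }f^n(a)\ne\alpha\}.$$
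For $\alpha=0$ these are the prime divisors of the orbit of $a$. The *zero density problem* asks for a proof that this set has natural density zero. It goes back to Odoni [O1, O2] and is recorded as the "zero density conjecture" in [Zh]. Any general statement must allow for two classical obstructions.

* The polynomial $z^3+2$ permutes $\mathbb F_p$ when $p\equiv2\pmod 3$, so all these primes divide the orbit of $0$. One may therefore have to enlarge $K$.
* The set $P_K(z^2,4,2)$ contains the primes at which $2$ has odd order, and these have positive density for every $K$. So some maps must be excluded. The map $z^2$ is *post-critically finite* (PCF), meaning that all its critical points have finite orbit.

Following Jones and Levy [JL], call $(f,\alpha)$ *eventually stable* if the number of closed points of the divisor $(f^n)^*\alpha$ on $\mathbb P^1_K$, counted with multiplicity, is bounded in $n$. For a polynomial $f$ and $\alpha\in K$, this is the number of irreducible factors of $f^n(z)-\alpha$.

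### Previous results

To my knowledge, the best results are the following.

* Odoni proved density zero for Sylvester's sequence [O1]. He also showed that, for each $\varepsilon>0$, the upper density is less than $\varepsilon$ for almost all monic integer polynomials of a given degree [O2].
* Jones [J] proved density zero for non-PCF monic quadratic polynomials over $\mathbb Z$ with irreducible iterates. Hamblen, Jones and Madhu [HJM] treated $z^d+\gamma$ with $\alpha=0$, over fields containing the $d$th roots of unity, under hypotheses that give eventual stability. Jones and Manes [JM] treated certain quadratic rational maps.
* Density zero also follows when the Galois groups of $f^n(z)-\alpha$ are large enough. This is known for specially constructed polynomials of each degree [Lo, BJ, Ka, Sp]. For cubic polynomials, Bridy and Tucker [BT] proved a finite index theorem assuming eventual stability, $abc$ and Vojta's conjecture.
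* For general $f$ and non-periodic $\alpha$, it was known that a positive proportion of primes lie outside $P_K(f,a,\alpha)$ [BGHKST]. Zhang [Zh] gives an effective version.

The fixed-point theorems of [BJKL, FR1, Ra] concern a transcendental base point. Transferring them to $\alpha\in K$ requires a finite index statement that is open in general; see [Ra, §1].

### New results

**Theorem A.** *Suppose that $f$ is not PCF and that $(f,\alpha)$ is eventually stable. Then there is an $N$ such that $P_L(f,a,\alpha)$ has density zero for every number field $L\supseteq K(f^{-N}(\alpha))$ and every $a\in\mathbb P^1(L)$.*

Call a critical point $c$ *separated* if its orbit is infinite and $f^i(c')\neq f^n(c)$ for every critical point $c'\ne c$ and all $1\le i\le n$. For example, this holds if the orbit of $c$ is infinite and meets no other critical orbit.

**Theorem B.** *Suppose that $(f,\alpha)$ is eventually stable and that either*

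1. *$f$ has a separated critical point of local degree $2$, or*
2. *$f=z^d+\gamma$ is not PCF and $K$ contains the $d$th roots of unity.*

*Then $P_K(f,a,\alpha)$ has density zero for every $a\in\mathbb P^1(K)$.*

Eventual stability can often be checked at a single prime. This gives statements with no irreducibility hypothesis.

**Corollary C.**

1. *The conclusion of Theorem A holds for every non-PCF polynomial $f\in K[z]$ and every $\alpha\in K$ that is non-integral at some prime of good reduction for $f$.*
2. *Fix $d\geq 2$ and order the monic $f\in\mathbb Z[z]$ of degree $d$ by height. For 100% of them, $P_{\mathbb Q}(f,a,\alpha)$ has density zero for all $a\in\mathbb Q$ and all $\alpha\in\mathbb Q\setminus\mathbb Z$. For a proportion at least $1-1/\zeta(d)$ of them, $P_{\mathbb Q}(f,a,0)$ has density zero for all $a\in\mathbb Q$.*

The extension in Theorem A cannot be chosen independently of $\alpha$.

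**Theorem D.** *The map $f(z)=4z(z+3)^2/(3z+1)^2$ is not PCF and has the following properties.*

1. *Every number field $K\ni\sqrt{-3}$ contains an $\alpha$ such that $(f,\alpha)$ is eventually stable and $P_K(f,f(\alpha),\alpha)$ has lower density at least $1/2$.*
2. *The profinite geometric iterated monodromy group of $f$ over $\mathbb C$ has fixed-point proportion at least $1/2$.*

Part 2 disproves the conjecture that only Chebyshev and Lattès maps have positive geometric fixed-point proportion ([FR1, Conjecture 7]; see also [Ra, FR2]). The martingale hypothesis in that conjecture is automatic in prime degree [BJKL, §5].

**What is not proved.** We do not treat PCF maps. Apart from flexible Lattès maps, these form finitely many geometric conjugacy classes for given $K$ and $d$ [BIJL]. We also do not remove the hypothesis of eventual stability. Jones and Levy conjectured that it holds for all non-periodic $\alpha$. The counterexample in [TZ] is a power map, and I know of none that is not PCF. Theorem A thus reduces the zero density problem for non-PCF maps, up to the necessary field extension, to their conjecture. Our $N$ is not effective.

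### Method

We use the key idea of Bridy, Jones, Kelsey and Lodge [BJKL], which builds on Jones's work [J]. One bounds the measure of the set of elements fixing an end of the preimage tree without computing the group. Instead one combines martingale convergence with local monodromy elements, whose fixed vertices can be read off from the critical orbits.

The groups in [BJKL] are self-similar, and their fixed-point counts form a martingale. We have neither property, and we proceed in three steps.

1. We take a limit of the groups acting on subtrees far from the root. Faltings's theorem puts analogues of the peripheral loops of [BJKL, §4.3] into this limit group. Such uses of Siegel's and Faltings's theorems go back to [J, HJM, B+]. Passing to the limit removes the need for primitive prime divisors.
2. We apply martingale convergence to the number of fixed *ends*.
3. We return to the original group using a measure on the stabilizer of an end, in the spirit of the size-biased trees of [LPP].

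## 2. Preliminaries

### Groups acting on trees

Let $T$ be a rooted $d$-ary tree, and let $T_v$ be the subtree formed by a vertex $v$ and its descendants. An *end* is an infinite path from the root. For $g\in\operatorname{Aut}T$, let

* $Y_n(g)$ be the number of fixed vertices at level $n$;
* $Z_n(g)$ be the number of vertices at level $n$ that lie on a fixed end;
* $Z(g)\in\{0,1,\dots,\infty\}$ be the number of fixed ends.

Then $Z_n\le Y_n$ and $Z_n\uparrow Z$. Let $F_v$ be the closed set of automorphisms fixing an end through $v$. Put $F=\{Z>0\}$. By König's lemma, $F$ is the decreasing intersection of the sets $\{Y_n>0\}$.

Let $H\le\operatorname{Aut}T$ be closed, with Haar probability measure $\mu_H$ and expectation $\mathbb E_H$. Write $H(n)$ for the pointwise stabilizer of level $n$, $H_v$ for the stabilizer of $v$, and $H^v$ for the group induced by $H_v$ on $T_v$. Put
$$\operatorname{FPP}(H)=\mu_H(F),\qquad \theta_k(H)=\mu_H(F\cap H(k)).$$

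Suppose that $H$ is transitive on every level, and let $v$ have level $n$. Then $[H:H_v]=d^n$, and $H^v$ depends only on $n$ up to isomorphism of trees. Summing over level $n$ gives
$$\mathbb E_HY_n=1,\qquad \mathbb E_HZ_n=\operatorname{FPP}(H^v),\qquad\text{and hence}\quad \mathbb E_HZ\le1. \tag{1}$$

We say that closed subgroups $H_j$ *converge* to a closed subgroup $H$ if, for each $n$, the groups $H_j$ and $H$ induce the same group on level $n$ for all large $j$. By diagonalization, every sequence has a convergent subsequence. If $H_j\to H$, then $\mu_{H_j}\to\mu_H$ weakly.

### Reduction to group theory

Let $\mathcal F_\alpha\subseteq\operatorname{Gal}(\overline K/K)$ be the set of elements that fix a point of $f^{-n}(\alpha)$ for every $n$. The following lemma is standard.

**Lemma 1.** *The upper density of $P_K(f,a,\alpha)$ is at most the Haar measure of $\mathcal F_\alpha$.*

*Proof.* Fix $n$. Discard the primes of bad reduction, those ramified in $K(f^{-n}(\alpha))$, and those above which two distinct points of $f^{-n}(\alpha)$ are congruent. Also discard those with $f^m(a)\equiv\alpha$ and $f^m(a)\ne\alpha$ for some $m<n$. Only finitely many primes are discarded.

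For a remaining prime of $P_K(f,a,\alpha)$, there is $m\ge n$ such that $f^{m-n}(a)$ is congruent to a point of $f^{-n}(\alpha)$. Frobenius fixes that point. Apply Chebotarev's theorem and let $n\to\infty$. ∎

Call $(f,\alpha)$ *stable* if, for every $n$, the set $f^{-n}(\alpha)$ is a single Galois orbit of size $d^n$. Then $T=\bigsqcup_n f^{-n}(\alpha)$ is a $d$-ary tree. The image $G$ of $\operatorname{Gal}(\overline K/K)$ in $\operatorname{Aut}T$ is closed and level-transitive.

**Theorem 2.** *Let $(f,\alpha)$ be stable.*

*(a) If $f$ is not PCF, then $\mu_G(F\cap G(N))=0$ for some $N$.*

*(b) Under either numbered hypothesis of Theorem B, $\operatorname{FPP}(G)=0$.*

*Theorem 2 implies Theorems A and B.* The number of closed points of $(f^n)^*\alpha$, counted with multiplicity, is nondecreasing in $n$. If it is bounded, it is constant for $n\ge n_0$. Then $(f,\beta)$ is stable over $K(\beta)$ for each $\beta\in f^{-n_0}(\alpha)$. Moreover $\mathcal F_\alpha$ is the union of the finitely many sets $\mathcal F_\beta\subseteq\operatorname{Gal}(\overline K/K(\beta))$.

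In case (b), each $\mathcal F_\beta$ is null. In case (a), each meets $\operatorname{Gal}(\overline K/K(f^{-N}(\alpha)))$ in a null set once $N$ is large. Now apply Lemma 1, over $K$ or over $L$ respectively. ∎

In §§3–6 we assume that $(f,\alpha)$ is stable. Fix an end $\xi=(x_0,x_1,\dots)$ of $T$ and put $G_j=G^{x_j}$. Identify each $T_{x_j}$ with one fixed $d$-ary tree. **Let $\Gamma$ be the limit of a convergent subsequence of $(G_j)$.** It is closed and level-transitive.

## 3. Inertia elements in the limit group

Write $e_i(y)$ for the local degree of $f^i$ at $y$.

**Lemma 3.** *Let $b\in\mathbb P^1(\overline K)$ have infinite orbit, let $\ell$ be a prime number, and let $n\ge1$. For all large $j$ there are $\tau\in G_j$, an integer $t$ with $\ell\nmid t$, and maps*
$$r:f^{-i}(x_j)\to f^{-i}(b)\qquad(0\le i\le n)$$
*commuting with $f$, such that*

* *the fibre of $r$ over $y\in f^{-i}(b)$ has $e_i(y)$ elements;*
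* *$\tau$ fixes $z\in f^{-i}(x_j)$ if and only if $e_i(r(z))$ divides $t$.*

*Proof.* For a non-archimedean valuation $v$ of $\overline K$, put $\lambda_v(y,z)=v(y_0z_1-y_1z_0)$, using $v$-primitive homogeneous coordinates. If $f$ has good reduction at $v$, Gauss's lemma gives
$$\lambda_v(f^j(y),\alpha)=\sum_{x\in f^{-j}(\alpha)}\lambda_v(y,x). \tag{2}$$

Choose a number field $K'\supseteq K$ over which all points of $f^{-3}(\alpha)$ and of $f^{-i}(b)$, $0\le i\le n$, are defined. As $d^3\geq 8$, we may choose distinct $\beta_1,\dots,\beta_6\in f^{-3}(\alpha)$. Let $\varphi\in K'(z)$ have divisor $\beta_1+\beta_2+\beta_3-\beta_4-\beta_5-\beta_6$. Choose a finite set $S$ of primes of $K'$ such that, for $\mathfrak p\notin S$ and $v=\operatorname{ord}_{\mathfrak p}$:

* $f$ has good reduction, and the residue characteristic exceeds $d$;
* reduction is injective on $f^{-3}(\alpha)$ and on each $f^{-i}(b)$ with $i\le n$;
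* $v(\varphi(y))=\sum_{s\le3}\lambda_v(y,\beta_s)-\sum_{s\ge4}\lambda_v(y,\beta_s)$ whenever $y$ is not one of the $\beta_s$.

*Step 1: for all large $j$, some $\mathfrak p\notin S$ satisfies $\ell\nmid\lambda_v(f^j(b),\alpha)$.*

The points $y_j=f^{j-3}(b)$ are distinct, so they avoid $f^{-3}(\alpha)$ for large $j$. By (2),
$$\lambda_v(f^j(b),\alpha)=\sum_{\beta\in f^{-3}(\alpha)}\lambda_v(y_j,\beta),$$
and at most one summand is nonzero. If the assertion fails for $j$, then $\ell$ divides $\operatorname{ord}_{\mathfrak p}\varphi(y_j)$ for every $\mathfrak p\notin S$.

Elements with this property lie in finitely many classes of $K'^\times/K'^{\times\ell}$. Hence $y_j$ lifts to a $K'$-point on one of finitely many curves $uW^\ell=\varphi(Y)$. Each is a cyclic cover of degree $\ell$ with six branch points, so it has genus $2(\ell-1)\ge2$. By Faltings's theorem [Fa], each has finitely many $K'$-points. So the assertion fails for only finitely many $j$.

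*Step 2: choosing a vertex.*

Take such a $\mathfrak p$, extend $v$ to $\overline K$, and apply (2) with $y=b$. Group the terms into orbits under the inertia group of $v$ over $K'$. The orbit of $x$ has size equal to the ramification index of $v$ in $K'(x)/K'$. It therefore contributes an integer $t$, namely $\lambda(b,x)$ computed with the normalized valuation of $K'(x)$.

Choose $x$ with $\ell\nmid t$. Then $t>0$, so $x\equiv b$. It suffices to construct $\tau$ and $r$ over $x$, since a Galois element carrying $x$ to $x_j$ transports them.

*Step 3: the local action.*

Let $E$ be the completion of the maximal unramified extension of $K'(x)_v$. Let $\tau\in\operatorname{Gal}(\overline E/E)$ map to a topological generator of the tame quotient. It fixes $x$.

The divisors $(f^i)^*x$ and $(f^i)^*b$ have the same reduction. So each $z\in f^{-i}(x)$ is congruent to a unique point $r(z)\in f^{-i}(b)$, and $r$ commutes with $f$.

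Fix $y\in f^{-i}(b)$ and put $e=e_i(y)$. This is a product of integers at most $d$, so it is prime to the residue characteristic. In integral coordinates centred at $y$ and $b$, the map $f^i$ has the form $u^eU(u)$ with $U\in\mathcal O_E[[u]]^\times$. By Hensel's lemma, $U=V^e$ with $V\in\mathcal O_E[[u]]^\times$.

The function $w=uV(u)$ is a Galois-equivariant coordinate on the residue disc of $y$. In this coordinate, $r^{-1}(y)$ is the set of $e$th roots of an element of $E$ of valuation $t$. The element $\tau$ multiplies each of them by $\zeta^t$, where $\zeta$ is a primitive $e$th root of unity. Both assertions follow. ∎

**Proposition 4.** *Suppose that $f$ is not PCF. There is $k\ge1$ with the following property. For every $m\ge0$ and every vertex $w$ of level $m+k$, with ancestor $v$ at level $m$, there is $\tau_w\in\Gamma$ such that*

*(i) $\tau_w$ fixes every vertex that is not a proper descendant of $v$;*

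*(ii) $\tau_w$ moves $w$;*

*(iii) if $\tau_w$ fixes a vertex of level $m+k$, it fixes all descendants of that vertex.*

*Proof.* Let $c$ be a critical point with infinite orbit, and let $\ell$ be a prime dividing $e_1(c)$. Let $\mathcal C$ be the set of critical points whose orbit meets that of $c$. Choose $b_0$ so far along the orbit of $c$ that every $c'\in\mathcal C$ satisfies $f^{s(c')}(c')=b_0$ for some $s(c')\ge1$. Put $k=\max_{c'\in\mathcal C} s(c')$.

Fix $m$ and put $b=f^m(b_0)$. Points of $\mathcal C$ have infinite orbit. So for any critical point $c'$,
$$f^i(c')=b\iff c'\in\mathcal C\ \text{ and }\ i=m+s(c'). \tag{3}$$

Apply Lemma 3 to $b$, $\ell$ and any $n\ge m+k$. By (3) we have $e_m(b_0)=1$, so there is a unique vertex $v$ of level $m$ with $r(v)=b_0$. For $y\in f^{-i}(b)$, the chain rule and (3) give three facts.

* If $e_i(y)>1$, then $i>m$ and $f^{i-m}(y)=b_0$. So $\tau$ satisfies (i) through level $n$.
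* We have $\ell\mid e_{m+s(c)}(c)$. So $\tau$ moves a vertex of level $m+s(c)$, and hence one of level $m+k$.
* If $i\ge m+k$, then $e_i(y)=e_{m+k}(f^{i-m-k}(y))$. So $\tau$ satisfies (iii) through level $n$.

Taking $j$ large in the subsequence defining $\Gamma$, we find an element of $\Gamma$ with these properties through level $n$. Since $n$ is arbitrary, compactness gives an element satisfying (i)–(iii) for some $w$. Its conjugates serve for all other $w$, by level-transitivity. ∎

## 4. The martingale argument

**Proposition 5.** *Suppose that $f$ is not PCF, and let $k$ be as in Proposition 4. Then $\liminf_{j\to\infty}\theta_k(G_j)=0$.*

*Proof.* We first work in $\Gamma$, with $\mu=\mu_\Gamma$. By (1), $Z$ is integrable. Let $M_m(g)$ be the average of $Z$ over the coset $g\Gamma(m)$. The martingale $(M_m)$ converges almost surely to $Z$, by Lévy's theorem. Hence the sets
$$B_m=\{g:|Z(g)-M_m(g)|\ge\tfrac12\}$$
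satisfy $\mu(B_m)\to0$.

For $v$ of level $m$, let $A_v$ be the set of $g\in\Gamma\cap F_v$ that fix all descendants of $v$ at level $m+k$. Put $\vartheta_m=\theta_k(\Gamma^v)$, which depends only on $m$. Then $\mu(A_v)=d^{-m}\vartheta_m$, so
$$\vartheta_m=\sum_v\mu(A_v). \tag{4}$$

Let $g\in A_v$, and let $w$ be a descendant of $v$ at level $m+k$.

*Claim: every end $\eta$ fixed by $g\tau_w$ is fixed by $g$ and avoids $w$.*

If $\eta$ avoids $v$, then $\tau_w\eta=\eta$ by (i), and the claim follows. Otherwise, let $w'$ be the vertex of $\eta$ at level $m+k$. The vertex $\tau_ww'$ is a descendant of $v$, so $g$ fixes it. Thus $w'=g\tau_ww'=\tau_ww'$. By (ii), $w'\ne w$. By (iii), $\tau_w\eta=\eta$, and hence $g\eta=\eta$. This proves the claim.

Now suppose that $g\in A_v\cap F_w$ and $Z(g)<\infty$. The claim gives $Z(g\tau_w)\le Z(g)-1$. On the other hand $\tau_w\in\Gamma(m)$, so $M_m(g\tau_w)=M_m(g)$. Therefore $g\in B_m$ or $g\tau_w\in B_m$.

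Fix $R\ge1$ and put $D_v=\{g\in\Gamma_v:Y_m(g)\le R\}$. This set is invariant under right multiplication by $\tau_w$, so
$$\mu(A_v\cap F_w\cap D_v)\le2\mu(B_m\cap D_v).$$
The set $A_v$ is covered by the $d^k$ sets $A_v\cap F_w$. An element $g$ lies in at most $R$ of the sets $D_v$, and in at most $Z(g)$ of the sets $A_v$. So (4) gives
$$\vartheta_m\le 2d^kR\,\mu(B_m)+\int_{\{Y_m>R\}}Z\,d\mu .$$
By (1), $\mu(Y_m>R)\le1/R$. Since $Z$ is integrable, the last term tends to $0$ as $R\to\infty$, uniformly in $m$. Letting first $m\to\infty$ and then $R\to\infty$ shows that $\vartheta_m\to0$.

Given $\varepsilon>0$, choose $m$ with $\vartheta_m<\varepsilon$. Then choose $n\ge k$ such that the elements of $\Gamma^v$ that are trivial on level $k$ and have $Y_n>0$ form a set of measure less than $\varepsilon$. This measure depends only on the group that $\Gamma$ induces on level $m+n$.

For infinitely many $j$, the group $G_j$ induces the same group on that level. For these $j$,
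$$\theta_k(G_{j+m})=\theta_k\big((G_j)^v\big)<\varepsilon .\qquad∎$$

## 5. Proof of Theorem 2(a)

Put $\delta_j=\operatorname{FPP}(G_j)$. By (1), $\delta_j=\mathbb E_GZ_j$ increases to a limit $\delta\le1$. Let $G_\xi=\bigcap_nG_{x_n}$ be the stabilizer of the end $\xi$.

**A measure on $G_\xi$.** Define measures on $G$ by
$$\nu_n(A)=d^n\mu_G(A\cap F_{x_n}).$$
Then $\nu_n\le\mu_{G_{x_n}}$, and $G_{x_n}\to G_\xi$ by compactness. Let $\nu$ be a weak limit of a subsequence of $(\nu_n)$. Then $\nu\le\mu_{G_\xi}$, so
$$\nu=\rho\,\mu_{G_\xi}\quad\text{for a measurable function }0\le\rho\le1.$$

The subgroup $G(N)$ is normal and $G$ is level-transitive. Hence
$$\nu_n(G(N))=\sum_{v\text{ of level }n}\mu_G(G(N)\cap F_v)\ge\mu_G(G(N)\cap F).$$
As $G(N)$ is open and closed in $G$, we may pass to the limit:
$$\mu_G(F\cap G(N))\le\nu(G(N)). \tag{5}$$
It therefore suffices to find an open subgroup of $G_\xi$ on which $\nu$ vanishes.

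**Subgroups of small measure and bounded index.** Let $W_j\le G_{x_j}$ be the subgroup fixing all descendants of $x_j$ at level $j+k$. It is open in $G$ and normal in $G_{x_j}$. Its index in $G_{x_j}$ is at most $C=(d^k)!$.

For $n\ge j$, the group $G_{x_j}$ is transitive on the $d^{n-j}$ descendants $v$ of $x_j$ at level $n$. Summing over them gives
$$\nu_n(W_j)=d^j\sum_v\mu_G(W_j\cap F_v)=\mathbb E_{G_j}\big[Z_{n-j}\mathbf 1_{G_j(k)}\big].$$
We have $Z_{n-j}\geq Z_0=\mathbf 1_F$. By (1) applied to $G_j$, the right side is therefore at most
$$\theta_k(G_j)+\mathbb E_{G_j}[Z_{n-j}-Z_0]=\theta_k(G_j)+\delta_n-\delta_j .$$
Put $V_j=W_j\cap G_\xi$. Letting $n\to\infty$ along our subsequence, we obtain
$$\nu(V_j)\le\theta_k(G_j)+\delta-\delta_j,\qquad [G_\xi:V_j]\le C.$$

**Passing to a limit.** By Proposition 5, $\nu(V_j)\to0$ along a subsequence. Refine it so that $V_j$ converges to a closed subgroup $V\le G_\xi$. The index of $V$ is at most $C$ on each finite level. So $[G_\xi:V]\le C$, and $V$ is open in $G_\xi$.

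The measures $\mu_{V_j}$ converge weakly to $\mu_V$, and all these measures are bounded by $C\mu_{G_\xi}$. Approximating $\rho$ in $L^1(\mu_{G_\xi})$ by continuous functions, we get
$$\int\rho\,d\mu_V=\lim_j\int\rho\,d\mu_{V_j}\le\lim_j C\,\nu(V_j)=0.$$
Thus $\nu(V)=0$. Choose $N$ with $G(N)\cap G_\xi\subseteq V$. Then (5) gives $\mu_G(F\cap G(N))=0$. This proves Theorem 2(a), and with it Theorem A. ∎

## 6. Proof of Theorem 2(b)

We first prove:

$(\ast)$ *For every $n\ge1$ and $g\in\Gamma$, there is $h\in\Gamma(n-1)$ with $Y_n(gh)=0$.*

In case 1, let $c$ be the given critical point. In case 2, let $c=0$, which is separated. Put $b=f^n(c)$. By separation, $f^{n-1}$ is unramified over $b$, and $c$ is the only ramification point of $f^n$ over $b$, with $e_n(c)=e_1(c)$.

Apply Lemma 3 with a prime $\ell\mid e_1(c)$. It yields $\tau\in\Gamma(n-1)$ that moves exactly $e_1(c)$ vertices of level $n$, all with the same parent.

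*Case 1.* Here $\tau$ is a transposition on level $n$. On that level, its conjugates generate a product $\prod_O\operatorname{Sym}(O)$, taken over the orbits $O$ of the group they generate. By level-transitivity, every $O$ has at least two elements. The element $g$ permutes these orbits. Choose $h$ in the normal closure of $\tau$ so that $gh$ is a full cycle on every $g$-stable orbit. Then $Y_n(gh)=0$.

*Case 2.* Siblings in $T$ differ by $d$th roots of unity, which lie in $K$. So an element of $G$ that fixes a vertex also fixes its siblings, and this property passes to $\Gamma$. For each vertex $v$ of level $n-1$, some conjugate $\tau_v$ of $\tau$ moves exactly the children of $v$ on level $n$. Let $h$ be the product of the $\tau_v$ over those $v$ whose children are fixed by $g$. Then $Y_n(gh)=0$.

This proves $(\ast)$.

Now take $h$ uniformly distributed in $\Gamma(n-1)$. Consider its action on the children of the vertices of level $n-1$ fixed by $g$. This action determines $Y_n(gh)$, and it is uniformly distributed in a group of order at most $(d!)^{Y_{n-1}(g)}$. By $(\ast)$, we have $Y_n(gh)=0$ with probability at least $(d!)^{-Y_{n-1}(g)}$.

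Put $p_n=\mu_\Gamma(Y_n>0)$. Since $\mu_\Gamma(Y_{n-1}>R)\le1/R$, it follows that
$$p_{n-1}-p_n\ge(d!)^{-R}\,(p_{n-1}-1/R)\qquad\text{for all }R\ge1.$$
The left side tends to $0$, so $\lim p_n\le1/R$ for every $R$. Hence $p_n\to0$.

For each $n$, some $G_j$ induces the same group as $\Gamma$ on level $n$. By (1),
$$\operatorname{FPP}(G)\le\mathbb E_GZ_j=\operatorname{FPP}(G_j)\le p_n.$$
Therefore $\operatorname{FPP}(G)=0$. This proves Theorem 2(b), and with it Theorem B. ∎

## 7. Proof of Corollary C

We use a criterion of Jones and Levy [JL], and include its short proof.

**Lemma 6.** *Suppose that $f$ has good reduction $\bar f$ at $\mathfrak p$, that $\bar f^{-1}(\bar\alpha)=\{\bar\alpha\}$ over the algebraic closure of the residue field, and that $f(\alpha)\ne\alpha$. Then $(f,\alpha)$ is eventually stable.*

*Proof.* Make a $\mathfrak p$-integral change of coordinates so that $\alpha=0$, and write $v=\operatorname{ord}_{\mathfrak p}$. The Taylor series of $f$ at $0$ is $\mathfrak p$-integral, and its constant and linear coefficients lie in $\mathfrak p$. So $v(f(z)-f(0))>v(z)$ whenever $0<v(z)<\infty$. By induction, $v(f^n(0))=v(f(0))$ for all $n\ge1$.

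The numerator of $f^n$ can be taken monic of degree $d^n$ and congruent to $z^{d^n}$ modulo $\mathfrak p$. Its constant term then has valuation $v(f(0))$. The constant term of each monic irreducible factor has positive valuation. So there are at most $v(f(0))$ factors, counted with multiplicity. ∎

Lemma 6 applies to a polynomial with good reduction at $\mathfrak p$ when $\bar\alpha=\infty$ and $\alpha\neq\infty$. This proves part 1.

The lemma also applies to $f=z^d+a_{d-1}z^{d-1}+\dots+a_0\in\mathbb Z[z]$ and $\alpha=0$, provided that $a_0\ne0$ and $\gcd(a_0,\dots,a_{d-1})>1$. These polynomials have density $1-1/\zeta(d)$. By Theorem B, part 2 will follow once we show that 100% of monic integer polynomials have a separated critical point of local degree $2$.

Fix $\varepsilon>0$. Suppose that $|a_i|\le H$ for all $i$, that $|a_{d-1}|\ge\varepsilon H$, and that $H$ is large. Implied constants may depend on $d$ and $\varepsilon$.

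On a circle of sufficiently large fixed radius, the term $(d-1)a_{d-1}z^{d-2}$ dominates the rest of $f'$. By Rouché's theorem, $d-2$ roots $c'$ of $f'$ are $O(1)$, and these satisfy $f(c')=O(H)$. The remaining root is simple and equals
$$c=-\tfrac{d-1}{d}a_{d-1}+O(1).$$
Thus $f(c)=c^{d-1}(c+a_{d-1})+O(H^{d-1})$, and $|f(c)|\gg H^d$.

Choose $r_1=O(H)$ with $r_1\ge4H$ and $r_1\ge|f(c')|$ for all $c'$. Put $r_{n+1}=2r_n^d$. For $|z|\ge4H$ we have $\frac12|z|^d\le|f(z)|\le2|z|^d$. Induction and the maximum principle now give
$$|f^n(c')|\le r_n,\qquad |f^n(c)|\ge4r_n\qquad(n\ge1).$$
The sequence $(r_n)$ increases to infinity, and the critical point $\infty$ is fixed. So $c$ is separated. The excluded polynomials have proportion tending to $\varepsilon$, and $\varepsilon$ is arbitrary. ∎

## 8. Sharpness and proof of Theorem D

Neither condition in Theorem B(1) can be dropped. The polynomial $z^3+2$ has a separated critical point, but of local degree $3$. The polynomial $z^5-5z^3+5z+5$ has four simple finite critical points, all with infinite orbit, but they share the critical values $3$ and $7$ in pairs. It is a Chebyshev polynomial plus a constant, so it permutes $\mathbb F_p$ for $p\equiv\pm2\pmod5$. In both cases $(f,0)$ is eventually stable by Lemma 6, and $P_{\mathbb Q}(f,0,0)$ has lower density at least $1/2$.

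*Proof of Theorem D.* We have $f(z)-4=4(z-1)^3/(3z+1)^2$, so $1$ is a critical point with $f(1)=4$. If $\operatorname{ord}_2z>0$, then $\operatorname{ord}_2f(z)=\operatorname{ord}_2z+2$. So the orbit of $1$ is infinite, and $f$ is not PCF.

With $s=t/4$, the equation $f(z)=t$ becomes the monic cubic
$$z(z+3)^2-s(3z+1)^2=0,\qquad\text{of discriminant }-2^8\,3^3\,s(s-1)^2 .$$
Up to squares, the discriminant is $-3t$. Every root satisfies
$$t=z\left(\frac{2(z+3)}{3z+1}\right)^2. \tag{6}$$

*Part 1.* Let $q\equiv1\pmod6$ be a prime power, so that $-3$ is a square in $\mathbb F_q$. If $t\in\mathbb F_q$ is a non-square, the cubic has non-square discriminant. It therefore has exactly one root $z\in\mathbb F_q$, and this root is a non-square by (6). Thus every non-square is the image of a non-square. It follows that $f$ permutes the non-squares, and all of them are periodic.

Now let $K\ni\sqrt{-3}$, and let $\alpha\in K$ have valuation $1$ at a prime above $3$. At that prime, $f$ reduces to $z^3$, and $f^n(\alpha)$ has valuation greater than $1$ for $n\geq1$. So $\alpha$ is not periodic, and $(f,\alpha)$ is eventually stable by Lemma 6.

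Since $\alpha$ is not a square in $K$, it is a non-square modulo half of all primes of $K$. All but finitely many of these primes have norm $\equiv1\pmod6$. Modulo such a prime $\alpha$ is periodic, so the prime belongs to $P_K(f,f(\alpha),\alpha)$.

*Part 2.* Let $t$ be transcendental over $\mathbb C$, and let $\sigma\in\operatorname{Gal}(\overline{\mathbb C(t)}/\mathbb C(t))$ send $\sqrt t$ to $-\sqrt t$. By the discriminant formula, $\sigma$ acts on $f^{-1}(t)$ as a transposition, so it fixes one root $z$. By (6), it sends $\sqrt z$ to $-\sqrt z$. We may therefore repeat the argument with $z$ in place of $t$, and we conclude that $\sigma$ fixes an end of the preimage tree. The set of such $\sigma$ has measure $1/2$. ∎
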